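\documentclass[a4paper]{amsart}

\usepackage[all]{xy}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Ao}{\ensuremath{\mathbb{A}^1}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KMW}{\mathbf{K}^{MW}}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\inthom}{\mathbf{Hom}}
\newcommand{\haut}{\operatorname{hAut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pt}{\operatorname{pt}}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

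\title[Exotic projective varieties]{$\Ao$-Fibre Homotopy Equivalences and
Exotic Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective complex varieties which are $\Ao$-weakly
equivalent but not homeomorphic. They come from a fibre bundle which is
trivial in $\Ao$-homotopy theory but not in topology. We also determine the
rational combinations of Chern numbers that are $\Ao$-homotopy invariants,
and show that one $\Ao$-homotopy type can contain infinitely many
$\Ao$-$h$-cobordism classes of toric varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks how much of a smooth projective variety is determined by its
$\Ao$-homotopy type. Asok and Morel \cite{AM} proposed to approach the question
in the spirit of surgery theory. They call a smooth proper morphism to $\Ao$ an
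\emph{$\Ao$-$h$-cobordism} if the inclusions of the fibres over $0$ and $1$ are
$\Ao$-weak equivalences. For rational surfaces over an algebraically closed
field, they showed that the resulting equivalence relation agrees with
$\Ao$-weak equivalence. Asok, Kebekus and Wendt \cite{AKW} compared the two
relations for $\PP^1$-bundles over $\PP^2$. To our knowledge, it has remained
open whether they ever differ. Note that $\Ao$-$h$-cobordant varieties have the
same Chern numbers, and over $\C$ they are diffeomorphic.

Our tool is the theory of fibre bundles under $\Ao$-localization. In
\cite{classify,Wendt}, Wendt classified bundles with fibre $F$ by maps to
$B\haut(F)$ and studied when they yield $\Ao$-fibre sequences. At the end of
\cite{Wendt}, he suggested using the $J$-homomorphism
$BGL_n\to B\haut(S^{2n,n})$ to compare $\Ao$-homotopy types with smooth
projective schemes. We use the analogous map $BG\to B\haut(F)$ for a projective
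variety $F$ with an action of $G$. A torsor killed by this map gives a bundle
with the $\Ao$-homotopy type of a product. We show that such a bundle can be
topologically exotic, cf.\ Theorem~\ref{thm:exotic}.

\begin{mainthm}
For every $n\geq 6$, there are smooth projective complex varieties $X$ and $X'$
of dimension $n$ which are $\Ao$-weakly equivalent, but for which $X(\C)$ and
$X'(\C)$ are not homeomorphic.
\end{mainthm}

In dimension six, $X'=Z\times\PP^1\times F$, where $Z$ is a Godeaux--Serre
surface with fundamental group $\Z/13$ and $F$ is the quintic del Pezzo
threefold. The variety $X$ is an $F$-bundle over $Z\times\PP^1$. The key point is
that the action of $SL_2$ on $F$, regarded as an element of
$\pi_{3,2}\haut(F)$, is divisible by $13$, while its effect on the first
Pontryagin class is not. We prove the divisibility by comparing $F$ with a linear
action on $\PP^3$. This is inspired by Petrie's exotic circle actions
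\cite{Petrie}; for the circle action on $F$ from that point of view, cf.\
\cite{Tolman,McDuff}.

The second result solves the $\Ao$-homotopy version of Hirzebruch's problem on
the invariance of Chern numbers, cf.\ Theorem~\ref{thm:chern}. The topological
version was solved by Kotschick \cite{Kotschick}, and we follow his strategy of
finding polynomial generators of the cobordism ring among projective bundles.

\begin{mainthm}
Let $k$ be a field of characteristic zero. A rational linear combination of
Chern numbers is an $\Ao$-homotopy invariant of smooth projective $k$-varieties
if and only if it is a linear combination of the numbers
$\chi_p(X)=\chi(X,\Omega^p_X)$.
\end{mainthm}

The examples needed here are toric and exist over any field. As an application,
we separate the two equivalence relations of Asok and Morel already among
rational varieties, cf.\ Theorem~\ref{thm:infinite}.

\begin{mainthm}
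Let $k$ be any field. In every dimension $n\geq 3$, there are $\Ao$-weakly
equivalent smooth projective toric varieties which are not
$\Ao$-$h$-cobordant. For $n\geq 4$, there is an $\Ao$-homotopy type containing
smooth projective toric varieties with unbounded $c_1^n$, and hence infinitely
many $\Ao$-$h$-cobordism classes.
\end{mainthm}

Unbounded Chern numbers on a fixed smooth manifold were found by Schreieder and
Tasin \cite{ST}. From them we take the idea of using projective bundles over
the product of a surface and a curve.

\emph{Structure of the paper:} Section~\ref{sec:prelims} collects the facts we
need on homotopy sheaves and associated bundles. Section~\ref{sec:quintic}
describes the quintic del Pezzo threefold and a map from it to $\PP^3$. In
Section~\ref{sec:divisibility}, we study the homotopy fibre of this map and
deduce the divisibility statement. Theorem~1 is proved in
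Section~\ref{sec:exotic}. Sections~\ref{sec:chern} and~\ref{sec:appl} depend
only on Section~\ref{sec:prelims} and contain the proofs of Theorems~2 and~3.

\section{Preliminaries on $\Ao$-homotopy theory}
\label{sec:prelims}

\subsection{Conventions}

A \emph{space} is a simplicial Nisnevich sheaf on the smooth schemes over a
field $k$. Limits, colimits, fibres, group actions and the internal mapping
spaces $\inthom$ and $\inthom_\bullet$ are derived with respect to the
simplicial model structure. We write $L$ for $\Ao$-localization. It preserves
finite products and connectedness \cite{MV}. Brackets $[-,-]$ and
$[-,-]_\bullet$ denote free and pointed $\Ao$-homotopy classes. We put
\[
S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q},\qquad
\Omega^{p,q}Y=\inthom_\bullet(S^{p,q},Y),\qquad
\pi_{p,q}(Y)=[S^{p,q},Y]_\bullet .
\]
There are $\Ao$-weak equivalences $\A^n\setminus 0\simeq S^{2n-1,n}$,
$\PP^1\simeq S^{2,1}$ and $SL_2\simeq S^{3,2}$. The symbol $\pi_nY$ denotes a
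homotopy sheaf, and $\pi_n^{\Ao}Y=\pi_nLY$. We will repeatedly use the following
form of properness, cf.\ \cite[Lemma 4.5 and Corollary 4.6]{Wendt}.

\begin{proposition}
\label{prop:proper}
Let $E\to B$ be a map to an $\Ao$-local space. If $W'\to W$ is an $\Ao$-weak
equivalence of spaces over $B$, then so is $W'\times_BE\to W\times_BE$.
\end{proposition}

\subsection{Homotopy sheaves}

The following results are due to Morel \cite{Morel,MorelStable}, cf.\ also
\cite{Bachmann}.

\begin{theorem}
\label{thm:morel}
Let $k$ be perfect, and let $Y$ be a pointed connected space.
\begin{enumerate}[(i)]
\item $Y$ is $\Ao$-local if and only if all $\pi_nY$ are strongly
$\Ao$-invariant. Strongly $\Ao$-invariant abelian sheaves are strictly
$\Ao$-invariant. Their sections over a connected smooth scheme inject into their
sections over the function field.
\item The $\Ao$-localization of sheaves of $S^1$-spectra preserves connectivity,
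and local spectra have strictly $\Ao$-invariant homotopy sheaves. If $Y$ is local
and $(n-1)$-connected with $\pi_nY$ abelian, then
$\pi_nY\cong\pi_nL\Sigma^\infty Y$.
\item If $Y$ is local, then $\Omega^{q,q}Y$ is connected, and its homotopy
sheaves are the contractions $(\pi_nY)_{-q}$. In particular
$\pi_{n+q,q}(Y)=(\pi_nY)_{-q}(k)$. Contraction is exact on strictly
$\Ao$-invariant sheaves.
\item Let $M$ be strictly $\Ao$-invariant and let $Z$ be smooth of dimension $d$.
Then $H^d(Z,M)$ is a quotient of a sum of groups $M_{-d}(k(z))$, for closed points
$z\in Z$.
\item For $n\geq 1$, every pointed map from $\Gm^{\wedge n}$ to a strictly
$\Ao$-invariant sheaf factors through a homomorphism from $\KMW_n$. For
$n\geq 2$, the space $L(\A^n\setminus 0)$ is $(n-2)$-connected with
$\pi_{n-1}=\KMW_n$, and $\pi_{2n-1,n}(\A^n\setminus 0)=GW(k)$.
\end{enumerate}
\end{theorem}

Over $\C$, the isomorphism $\pi_{2n-1,n}(\A^n\setminus 0)=GW(\C)\cong\Z$ is given
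by the degree on complex points. We need two computations beyond the first
homotopy sheaf.

\begin{proposition}
\label{prop:stems}
Let $k=\C$. The group $(\pi_2^{\Ao}SL_2)_{-3}(\C)$ is killed by $24$. The group
$(\pi_4^{\Ao}(\A^4\setminus 0))_{-5}(\C)$ has order at most $2$.
\end{proposition}

\begin{proof}
By \cite{AF}, there are exact sequences
\[
0\to\mathbf{T}'_4\to\pi_2^{\Ao}SL_2\to\mathbf{GW}^2_3\to 0,\qquad
\mathbf{I}^5\to\mathbf{T}'_4\to\mathbf{S}'_4\to 0,
\]
where $\mathbf{S}'_4$ is a quotient of $\KM_4/12$. By \cite[Section 7]{ABH},
there is an exact sequence
\[
0\to\KM_6/24\to\pi_4^{\Ao}(\A^4\setminus 0)\to\mathbf{GW}^4_5.
\]
Contract these three times and five times, respectively. The claims follow from
$I^2(\C)=0$, $K^M_1(\C)/24=0$ and $GW^{-1}_0(\C)=\Z/2$.
\end{proof}

\subsection{Associated bundles}

Let $G$ be $\Gm$, or let $G$ be $SL_2$ with $k$ perfect. Put $\GG=LG$. Then
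$B\GG$ is $\Ao$-local; for $SL_2$ this follows from
Theorem~\ref{thm:morel}(i). A $G$-torsor $Q$ over a smooth variety $B$ has a
class $c_Q\in[B,B\GG]$. For $G=\Gm$, this gives $[B,B\Gm]=\Pic(B)$.

Let $F$ be a smooth projective $G$-variety, and put $F_Q=(Q\times F)/G$. The
group $\GG$ acts on $LF$, which defines $\theta:\GG\to\haut(LF)$.

\begin{lemma}
\label{lem:bundles}
\begin{enumerate}[(i)]
\item Let $Q'$ be a $G$-torsor over $B'$, and let $f:B'\to B$ be an isomorphism
in the $\Ao$-homotopy category with $c_Q\circ f=c_{Q'}$. Then $F_{Q'}$ and $F_Q$
are $\Ao$-weakly equivalent.
\item Suppose that $c_Q$ factors in the $\Ao$-homotopy category as
$B\to\Sigma A\to B\GG$, where the second map is adjoint to a pointed map
$g:A\to\GG$. If $\theta\circ g$ is null-homotopic, then $F_Q$ is $\Ao$-weakly
equivalent to $B\times F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a space $W$ over $B\GG$, let $E_W$ be the pullback of the Borel construction
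$(LF)_{h\GG}\to B\GG$. Locally on $B$, the map $F_Q\to E_B$ has the form
$U\times F\to U\times LF$. It is therefore a homotopy colimit of $\Ao$-weak
equivalences, and hence is one itself. By Proposition~\ref{prop:proper},
$E_W\to E_{LW}$ is an $\Ao$-weak equivalence for all $W$. This proves (i),
because $f$ is an equivalence $LB'\to LB$ over $B\GG$.

For (ii), put $W=\Sigma A$. The bundle $E_W$ is classified by the adjoint of
$\theta\circ g$, so $E_W\simeq W\times LF$ over $W$. We pull back along
$B\to LW$ and apply Proposition~\ref{prop:proper} over $LW$. This gives
$\Ao$-weak equivalences
\[
E_B=B\times_{LW}E_{LW}\longleftarrow (B\times_{LW}W)\times LF
\longrightarrow B\times LF.\qedhere
\]
\end{proof}

\section{The quintic del Pezzo threefold}
\label{sec:quintic}

In this section and the next two, $k=\C$. The group $SL_2$ acts on the space
$\PP^6$ of binary sextics $\sum\binom{6}{i}a_iu^{6-i}v^i$. Let $F\subset\PP^6$ be
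the invariant subvariety defined by
\begin{equation}
\label{eq:quintic}
\begin{gathered}
a_0a_4-4a_1a_3+3a_2^2=0,\qquad a_0a_5-3a_1a_4+2a_2a_3=0,\\
a_0a_6-9a_2a_4+8a_3^2=0,\\
a_1a_6-3a_2a_5+2a_3a_4=0,\qquad a_2a_6-4a_3a_5+3a_4^2=0.
\end{gathered}
\end{equation}
It is a smooth irreducible threefold, the del Pezzo threefold of degree five,
cf.\ \cite{MU}. Under the diagonal torus $T\subset SL_2$, the coordinate $a_i$ has
weight $2i-6$. The equations are symmetric under $a_i\leftrightarrow a_{6-i}$.

On $F$, the equations $a_0=a_1=0$ imply successively that $a_2$, $a_3$ and $a_4$
vanish. Hence there is a $T$-equivariant morphism
\[
\varphi=(a_0:a_1:a_5:a_6):F\longrightarrow P:=\PP^3 .
\]
Let $V_0,V_1,V_2,V_3\subset F$ be the open sets on which $a_0,a_1,a_5,a_6$,
respectively, do not vanish. Put $U_i=V_0\cup\dots\cup V_i$, so that $U_3=F$. Let
$V_i'$ and $U_i'$ be the corresponding open subsets of $P$.

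\begin{lemma}
\label{lem:charts}
\begin{enumerate}[(i)]
\item Each $V_i$ is isomorphic to $\A^3$ with a linear $T$-action. Up to a common
sign, the weights are $(2,4,6)$ for $i=0,3$ and $(-2,2,8)$ for $i=1,2$. For
$i\geq 1$, we have $V_i\cap U_{i-1}\cong(\A^i\setminus 0)\times\A^{3-i}$.
\item The map $V_i\cap U_{i-1}\to V_i'\cap U_{i-1}'$ is an $\Ao$-weak equivalence
for $i=1$. For $i=2,3$, it is equivalent to a self-map of $\A^i\setminus 0$ of
degree $5$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a_0=1$, the first three equations express $a_4,a_5,a_6$ as polynomials in
$a_1,a_2,a_3$. If $a_1=1$, put $b=a_5+\frac12a_2a_4$. Then
\[
a_4=\tfrac13a_0b+\tfrac12a_2^3,\quad
a_3=\tfrac14(a_0a_4+3a_2^2),\quad
a_5=b-\tfrac12a_2a_4,\quad
a_6=3a_2a_5-2a_3a_4 .
\]
So $(a_1,a_2,a_3)$ and $(a_0,a_2,b)$ define closed immersions of $V_0$ and $V_1$
into $\A^3$. They are isomorphisms because $F$ has dimension three. By symmetry,
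$V_2$ has coordinates $(a_6,a_4,b')$ with $b'=a_1+\frac12a_2a_4$, and $V_3$ has
coordinates $(a_5,a_4,a_3)$. The weights can be read off.

The complement of $U_{i-1}$ in $V_i$ is $\{a_0=0\}$ for $i=1$, it is
$\{a_4=b'=0\}$ for $i=2$, and it is the origin for $i=3$. This proves (i) and the
case $i=1$ of (ii).

For $i=2$, the map in (ii) is equivalent to $(a_4,b')\mapsto(a_0,a_1)$ on the
plane $a_6=0$. This is weighted homogeneous, with weights proportional to $(1,4)$
on the source and $(5,4)$ on the target. Its degree is therefore $20/4=5$. For
$i=3$, the map $(a_5,a_4,a_3)\mapsto(a_5,a_1,a_0)$ has weights $(1,2,3)$ and
$(1,5,6)$, so its degree is $30/6=5$.
\end{proof}

In particular, $U_0$ is $\Ao$-contractible, and up to $\Ao$-weak equivalence $U_i$
arises from $U_{i-1}$ by attaching a cone along $\A^i\setminus 0$. The map
$\varphi$ has degrees $1,1,5,5$ on the four cells.

Let $x$ be the equivariant first Chern class of $\OO(1)$, and let $s$ be a
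generator of $H^2(BT)$. Cohomology of a variety means singular cohomology of its
complex points.

\begin{lemma}
\label{lem:equivariant}
There is an isomorphism
\[
H^*_T(F;\Z[\tfrac15])\cong\Z[\tfrac15][s,x]/(x^4-52s^2x^2+576s^4).
\]
The equivariant first Pontryagin class of $F$ is $\frac15(424s^2-4x^2)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:charts}, $\varphi^*$ is an isomorphism on cohomology with
coefficients in $\Z[\frac15]$. Hence it is one on equivariant cohomology. The
relation for $P$ is $(x^2-36s^2)(x^2-16s^2)=0$.

A class is determined by its restrictions to the four fixed points. At the
origins of $V_0$ and $V_3$, we have $x=\pm6s$ and $p_1=(4+16+36)s^2=56s^2$. At
those of $V_1$ and $V_2$, we have $x=\pm4s$ and $p_1=(4+4+64)s^2=72s^2$. The
stated class has the same restrictions.
\end{proof}

Everything below rests on the fact that $13$ divides $52$ but not $424$.

\section{Divisibility of the action}
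\label{sec:divisibility}

Let $\Phi$ be the fibre of $L\varphi:LF\to LP$. We first show that $\Phi$ is
$5$-primary. Let $\widetilde\varphi:\widetilde F\to\A^4\setminus 0$ be the map of
$\Gm$-torsors associated with $\OO(1)$ that lies over $\varphi$. Applying
Proposition~\ref{prop:proper} over $B\Gm$ shows that $\Phi$ is also the fibre of
$L\widetilde\varphi$.

We write $\widetilde U_i\subset\widetilde F$ for the preimage of $U_i$. Over each
pair of charts $V_i\to V_i'$, the two torsors are compatibly trivialized by the
coordinate that does not vanish there.

\subsection{The fibre of the comparison map}

\begin{lemma}
\label{lem:pione}
The space $\Phi$ is connected, and $\pi_1\Phi$ is a quotient of $\KMW_2$.
\end{lemma}

\begin{proof}
Since $L(\A^4\setminus 0)$ is $2$-connected, it suffices to prove this for
$L\widetilde F$. By Lemma~\ref{lem:charts},
$\widetilde U_1\simeq\A^2\setminus 0$, so the claim holds for $L\widetilde U_1$.

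Let $i\in\{2,3\}$, and suppose that it holds for $L\widetilde U_{i-1}$. The space
$\widetilde U_i$ is $\Ao$-weakly equivalent to the pushout $Y$ of
\[
L\widetilde U_{i-1}\longleftarrow\Gm\times L(\A^i\setminus 0)\longrightarrow\Gm .
\]
The right-hand map has connected fibres, hence so does $L\widetilde U_{i-1}\to Y$.
Thus $Y$ is connected and $\pi_1Y$ is a quotient of $\KMW_2$.

The map $\pi_1Y\to\pi_1LY$ is universal among maps to strongly $\Ao$-invariant
sheaves of groups. Its image $I$ is an $\Ao$-invariant quotient of $\KMW_2$. Every
$\Ao$-invariant quotient of a strongly $\Ao$-invariant abelian sheaf is strongly
$\Ao$-invariant, by \cite[Proposition 2.8]{Whitehead}. By universality, the
identity of $\pi_1LY$ factors through $I$. So $\pi_1LY=I$.
\end{proof}

We call a pointed space $Y$ \emph{acyclic} if $L\Sigma^\infty Y[\frac15]=0$, where
$\Sigma^\infty$ is the reduced $S^1$-suspension spectrum.

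\begin{lemma}
\label{lem:acyclic}
The space $\Phi$ is acyclic.
\end{lemma}

\begin{proof}
The quotient $\widetilde U_i/\widetilde U_{i-1}$ is $\Ao$-weakly equivalent to
$(\Gm)_+\wedge S^{2i,i}$. By Lemma~\ref{lem:charts}, $\widetilde\varphi$ induces
on it the smash product of the identity with a map of degree $1$ or $5$. Hence
$L\Sigma^\infty\widetilde\varphi[\frac15]$ is an equivalence.

Put $A=S^{6,4}$, and pull back $L\widetilde\varphi$ along an $\Ao$-weak
equivalence $\Sigma A\to L(\A^4\setminus 0)$. We get $E\to\Sigma A$ with fibre
$\Phi$. By Proposition~\ref{prop:proper}, this map is again a stable $\Ao$-weak
equivalence after inverting $5$.

By homotopy distributivity, $E$ is a pushout of
$\Phi\leftarrow A\times\Phi\to\Phi$ in which one map is the projection. So
$E\to\Sigma A$ factors as
\[
E\longrightarrow E/\Phi\simeq\Sigma A\wedge\Phi_+\longrightarrow\Sigma A .
\]
Stably, the first map has cofibre $\Sigma\Phi$ and the second has fibre
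$\Sigma A\wedge\Phi$. Therefore the spectrum $N=L\Sigma^\infty\Phi[\frac15]$
satisfies $N\simeq L(A\wedge N)$. As $A$ is a double suspension,
Theorem~\ref{thm:morel}(ii) shows that $N$ is $n$-connected for every $n$. Hence
$N=0$.
\end{proof}

In topology, a space that is acyclic in this sense can have infinite homotopy
groups, because of the action of its fundamental group. The next lemma excludes
this here.

\begin{lemma}
\label{lem:action}
Let $\pi$ be a quotient of $\KMW_2$ with $\pi[\frac15]=0$. Every action of $\pi$
on a strictly $\Ao$-invariant sheaf $M$ of $\Z[\frac15]$-modules is trivial.
\end{lemma}

\begin{proof}
It suffices to consider sections over a finitely generated field $K/\C$. The
group $\pi(K)$ is generated by symbols $[u][v]$. Write the action of such a symbol
as $1+e(u,v)$. For $m\in M(K)$, the map
\[
\Gm^4\longrightarrow M|_K,\qquad (u,v,u',v')\longmapsto e(u,v)\,e(u',v')\,m
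\]
vanishes when any of the four variables is $1$. It therefore factors through
$\KMW_4$.

Since $-1=\sqrt{-1}^{\,2}$, we have $\langle-1\rangle=1$, $[-1]=2[\sqrt{-1}]$ and
$2[-1]=0$. So $[-1][-1]=0$. The relation $[u][u]=[u][-1]$ and graded
commutativity now give $[u][v][u][v]=0$. Hence $e=e(u,v)$ satisfies $e^2=0$ on
$M(K)$. For large $c$, we have $1=(1+e)^{5^c}=1+5^ce$, and so $e=0$.
\end{proof}

\begin{proposition}
\label{prop:primary}
For all $n\geq 1$, we have $(\pi_n\Phi)[\frac15]=0$.
\end{proposition}

\begin{proof}
Let $Y$ be the $(n-1)$-connected cover of $\Phi$, and let $Y'$ be the
$n$-connected cover. Both are local. Suppose that $Y$ is acyclic; for $n=1$, this
is Lemma~\ref{lem:acyclic}. The sheaf $\pi=\pi_n\Phi$ is abelian, by
Lemma~\ref{lem:pione} if $n=1$. So Theorem~\ref{thm:morel}(ii) gives
$\pi[\frac15]=0$. It remains to show that $Y'$ is acyclic.

The space $K=K(\pi,n)$ is acyclic, as can be checked on stalks, and
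$Y=Y'_{h\Omega K}$. Let $N$ be the fibre of
\[
L\Sigma^\infty_+Y'[\tfrac15]\longrightarrow L\Sigma^\infty_+\pt[\tfrac15],
\]
with its action of $\Omega K$. Since $Y$ and $K$ are acyclic, $L(N_{h\Omega K})=0$.

Suppose that $N\neq 0$, and let $M=\pi_mN$ be its lowest nonzero homotopy sheaf.
The group $\Omega K$ acts trivially on $M$. This is clear for $n\geq 2$, and for
$n=1$ it follows from Lemmas~\ref{lem:pione} and~\ref{lem:action}. So the nonzero
Postnikov map $N\to\Sigma^mM$ factors through $N_{h\Omega K}$. This is impossible,
because $\Sigma^mM$ is local. Hence $N=0$.
\end{proof}

\subsection{The class of the action}

In what follows, $\inthom(F,LF)$ is pointed by the identity and $\inthom(F,LP)$ by
$\varphi$. We write the groups $\pi_{3,2}$ multiplicatively.

\begin{corollary}
\label{cor:reflect}
An element $\alpha\in\pi_{3,2}\inthom(F,LF)$ is a $13$th power if its image
$\varphi_*\alpha\in\pi_{3,2}\inthom(F,LP)$ is one.
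\end{corollary}

\begin{proof}
Let $C$ be the cofibre of the self-map $q(u,v)=(u^{13},v)$ of $\Gm\wedge\Gm$. The
self-map $\Sigma q$ of $S^{3,2}$ has degree $13$. By the Puppe sequence, an element
of any group $\pi_{3,2}(Y)$ is a $13$th power if and only if its composite with
$C\to S^{3,2}$ is null.

The map $q^*$ acts on the connected space $\Omega^{2,2}\Phi$ and induces
multiplication by $13$ on its homotopy sheaves. By Proposition~\ref{prop:primary},
it is an equivalence. So its fibre $\inthom_\bullet(C,\Phi)$ is contractible. As
$\Phi$ is connected, $\Phi\to\inthom(C,\Phi)$ is an equivalence. As $LP$ is
connected, it follows that the following square is cartesian:
\[
\xymatrix{
LF\ar[r]\ar[d]_{\varphi}&\inthom(C,LF)\ar[d]\\
LP\ar[r]&\inthom(C,LP).
}
\]
Applying $\inthom(F,-)$, we see that a pointed map $C\to\inthom(F,LF)$ is null if
its composite with $\varphi$ is null.
\end{proof}

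Let $\theta\in\pi_{3,2}\inthom(F,LF)$ be the class of the action of $SL_2$ on $F$.

\begin{lemma}
\label{lem:image}
The element $\varphi_*\theta$ is a $13$th power.
\end{lemma}

\begin{proof}
Put $\Gamma_i=\pi_{3,2}\inthom(U_i,LP)$. The cell structure of $F$ gives exact
sequences
\[
\pi_{3+2i,2+i}(P)\longrightarrow\Gamma_i\longrightarrow\Gamma_{i-1}
\qquad(i=1,2,3).
\]
We have $\pi_1^{\Ao}P=\Gm$, and $\pi_n^{\Ao}P=\pi_n^{\Ao}(\A^4\setminus 0)$ for
$n\geq 2$. Theorem~\ref{thm:morel} and Proposition~\ref{prop:stems} therefore give
\[
\Gamma_0=\pi_{3,2}(P)=0,\qquad\pi_{5,3}(P)=0,\qquad\pi_{7,4}(P)=\Z,\qquad
|\pi_{9,5}(P)|\leq 2 .
\]
So $\Gamma_2$ is a quotient of $\pi_{7,4}(P)$, and the kernel of
$\Gamma_3\to\Gamma_2$ has order at most $2$.

Now pass to complex points. An element $\alpha\in\Gamma_3$ gives a map
$S^3\times F(\C)\to\C\PP^3$ extending $\varphi$. Let
\[
d(\alpha)\in H^7\bigl(S^3\times F(\C),F(\C);\pi_7\C\PP^3\bigr)=H^4(F;\Z)
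\]
be its primary difference from $\varphi\circ\operatorname{pr}_2$. The homomorphism
$d$ factors through $\Gamma_2$, since $H^4(F)=H^4(U_2)$. On the image of
$\pi_{7,4}(P)$, it is given by the realization isomorphism
$\pi_{7,4}(P)\cong\pi_7(\C\PP^3)$. Hence $\ker d$ has order at most $2$, and in
particular is central.

Let $SL_2$ act on $P$ by the sum of the standard representation and a trivial one
of rank two. Let $\gamma\in\Gamma_3$ be the class of $g\mapsto g\circ\varphi$. We
compare $d(\gamma)$ with $d(\varphi_*\theta)$.

For $Y=F$ or $Y=P$, form the $Y(\C)$-bundle over $S^4$ whose clutching function is
the action of $SU(2)$. Let $\sigma\in H^4(S^4)$ be the second Chern class of the
underlying principal bundle. Over each hemisphere, the classifying map of $x$ is
compressed into $\C\PP^3\subset\C\PP^\infty$ by $\varphi$ or by the identity,
respectively. The obstruction to a global compression is $x^4$. So, up to a
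universal sign, $x^4\in H^4(S^4)\otimes H^4(Y)$ is $\sigma$ times the primary
difference of the two compressions on the equator.

For $Y=P$, we have $x^4=-\sigma x^2$. Pulling back by $\varphi$ gives
$d(\gamma)=\pm x^2$. For $Y=F$, we use that $SL_2$-equivariant cohomology injects
into $T$-equivariant cohomology, with $c_2\mapsto-s^2$. All the groups involved are
torsion-free, so Lemma~\ref{lem:equivariant} gives $x^4=-52\sigma x^2$. Hence
$d(\varphi_*\theta)=\pm52x^2$.

It follows that $\varphi_*\theta=\gamma^{\pm52}\tau$, where $\tau$ is central and
$\tau^2=1$. Thus $\varphi_*\theta=(\gamma^{\pm4}\tau)^{13}$.
\end{proof}

\begin{theorem}
\label{thm:divisible}
The class $\theta$ is a $13$th power. If $A$ is a pointed space and
$g\in[A,SL_2]_\bullet$ satisfies $g^{13}=1$, then $\theta\circ g:A\to\haut(LF)$ is
null-homotopic.
\end{theorem}

\begin{proof}
The first assertion follows from Corollary~\ref{cor:reflect} and
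Lemma~\ref{lem:image}. The $13$th power map $\mu$ of the group $SL_2$ represents
$13$ times the identity in $\pi_{3,2}(SL_2)$. So $\theta=\theta'\circ\mu$ for some
$\theta'$, and $\theta\circ g=\theta'\circ g^{13}$ is null in $\inthom(F,LF)$. It
is then also null in $\haut(LF)$, which is a union of components of that space.
\end{proof}

\section{Varieties which are not homeomorphic}
\label{sec:exotic}

Let $\zeta$ be a primitive $13$th root of unity. The matrix
$\operatorname{diag}(1,\zeta,\zeta^2,\zeta^3)$ generates a free action of $\Z/13$
on the Fermat surface of degree $13$ in $\PP^3$. The quotient $Z$ is a smooth
projective surface with fundamental group $\Z/13$. Its Euler characteristic is
$1599/13=123$, so $b_2(Z)=121$.

A nontrivial character of $\pi_1Z(\C)$ defines $t\in\Pic(Z)$, of order $13$ both in
$\Pic(Z)$ and in $H^2(Z;\Z)$. The zero-cycle $t^2$ is torsion, and $Z$ has trivial
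Albanese variety. So $t^2=0$ in $CH^2(Z)$ by Rojtman's theorem \cite{Rojtman}.

Put $B=Z\times\PP^1$, and let $h$ be the class of $\OO_{\PP^1}(1)$. For $r\in\Z$,
let $Q_r$ be the $SL_2$-torsor induced from the $T$-torsor with class $t+rh$. We
put $X=F_{Q_{48}}$. This is a smooth projective variety of dimension six.

\begin{proposition}
\label{prop:trivial}
The variety $X$ is $\Ao$-weakly equivalent to $B\times F$.
\end{proposition}

\begin{proof}
Put $\GG=LSL_2$. The space $B\GG$ is simply connected, with $\pi_2=\KMW_2$. The
composite
\[
\kappa:B\GG\longrightarrow K(\KMW_2,2)\longrightarrow K(\KM_2,2)
\]
is a characteristic class with values in $CH^2$, hence an integer multiple of
$c_2$. We will use the exact sequences
$0\to\mathbf{I}^{n+1}\to\KMW_n\to\KM_n\to 0$.

Since $Z$ is a surface, $[Z,B\GG]=H^2(Z,\KMW_2)$. This group injects into
$CH^2(Z)$, because $I^3$ vanishes for function fields of complex surfaces. The
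restriction of $Q_1$ to a fibre $Z\subset B$ has $c_2=-t^2=0$, so its classifying
map is null. Thus $c_{Q_1}$ factors through $B/Z=Z_+\wedge\PP^1\simeq\Sigma A$,
where $A=Z_+\wedge\Gm$. The factorization is an element $g$ of the group
\[
\Gamma=[\Sigma A,B\GG]_\bullet=[A,\GG]_\bullet=[Z,\Omega^{1,1}\GG].
\]

By Theorem~\ref{thm:morel}(iii), the space $\Omega^{1,1}\GG$ is connected with
$\pi_1=\KMW_1$. Its Postnikov tower gives an exact sequence
\[
H^2\bigl(Z,(\pi_2\GG)_{-1}\bigr)\longrightarrow\Gamma\longrightarrow H^1(Z,\KMW_1).
\]
The left-hand group is killed by $24$, by Theorem~\ref{thm:morel}(iv) and
Proposition~\ref{prop:stems}. The kernel of $H^1(Z,\KMW_1)\to\Pic(Z)$ is killed by
$2$, since $2\mathbf{I}^2=0$ over $\C$. So every element in the kernel of
$\Gamma\to\Pic(Z)$ has order dividing $48$.

The map $\Gamma\to\Pic(Z)$ is induced by $\kappa$, where $\Pic(Z)$ is embedded in
$CH^2(B)$ by multiplication with $h$. Since $c_2(Q_1)=-2th$, the image of $g$ is a
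multiple of $t$. Therefore $(g^{48})^{13}=1$.

Finally, let $\nu$ be the $48$-fold sum of the identity of
$\PP^1\simeq S^1\wedge\Gm$. Then $\id\times\nu$ pulls back $t+h$ to $t+48h$. So
$c_{Q_{48}}=c_{Q_1}\circ(\id\times\nu)$ factors through the element $g^{48}$ of
$\Gamma$. The claim follows from Theorem~\ref{thm:divisible} and
Lemma~\ref{lem:bundles}(ii).
\end{proof}

\begin{theorem}
\label{thm:exotic}
For every $m\geq 0$, the varieties $X\times\PP^m$ and $B\times F\times\PP^m$ are
$\Ao$-weakly equivalent, and their complex points are not homeomorphic.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:trivial}. For the second, we
use coefficients in $R=\Z_{(13)}$. The class $p_1\in H^4(-;R)$ is a homeomorphism
invariant. Indeed, the homotopy groups of $TOP/O$ in degrees at most $4$ are finite
$2$-groups \cite{KS}, so $H^4(BTOP;R)=H^4(BO;R)$.

We specialize Lemma~\ref{lem:equivariant} to $s=t+48h$. Then $s^2=96th$, so
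$52s^2=0$ and $s^4=0$. By the Leray--Hirsch theorem, both varieties have cohomology
ring
\[
\mathcal{H}=H^*(Z;R)[h,x,y]/(h^2,x^4,y^{m+1}).
\]
The Pontryagin classes of the product and of $X\times\PP^m$ are, respectively,
\[
p'=p_1(Z)-\tfrac45x^2+(m+1)y^2
\qquad\text{and}\qquad
p=p'+\tfrac{424\cdot96}{5}\,th .
\]
Let $\mathcal{S}\subset\mathcal{H}$ be the subring generated by $H^*(Z;R)$, $x$ and
$y$. Then $p\notin\mathcal{S}$, because $424\cdot 96$ is prime to $13$. It suffices
to show that $\psi(p')\in\mathcal{S}$ for every graded ring automorphism $\psi$ of
$\mathcal{H}$.

Consider a rational class $w=z+bh+cx+ey$ with $z\in H^2(Z;\Q)$; if $m=0$, omit $y$
and $e$. Up to a nonzero constant, the top power of $w$ is
\[
(z\cdot z)\,b\,c^3e^m .
\]
The quadratic form $z\cdot z$ is nondegenerate of rank $121$, hence irreducible. By
unique factorization, $\psi$ preserves it up to a scalar and permutes the linear
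factors up to scalars. So $\psi$ preserves $H^2(Z;\Q)$ and permutes the lines
spanned by $h$, $x$ and $y$.

All torsion in $\mathcal{H}^2$ lies in $H^2(Z;R)$. It follows that $\psi$ preserves
$H^2(Z;R)$. By Poincar\'e duality, products of such classes span $H^4(Z;R)$, so
$\psi(p_1(Z))\in\mathcal{S}$. Rationally $x^2\neq 0=h^2$, so $\psi$ does not map the
line of $x$ to that of $h$. Hence $\psi(x)\in\mathcal{S}$. In the same way,
$\psi(y)\in\mathcal{S}$ unless $y^2=0$. Thus $\psi(p')\in\mathcal{S}$.
\end{proof}

\section{Characterization of the invariant Chern numbers}
\label{sec:chern}

From now on, $k$ is any field. We use a self-equivalence of the projective line
which plays the role of complex conjugation. Let $\eta:\A^2\setminus 0\to\PP^1$ be
the quotient map.

\begin{lemma}
\label{lem:conjugation}
There is an automorphism $\rho$ of $\PP^1$ in the $\Ao$-homotopy category which acts
by $-1$ on $\Pic(\PP^1)$ and satisfies $\rho\circ\eta=\eta$.
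\end{lemma}

\begin{proof}
Taking the first column gives $\Ao$-bundles $SL_2\to\A^2\setminus 0$ and
$SL_2/T\to\PP^1$. They identify $\eta$ with the $T$-torsor $SL_2\to SL_2/T$. Right
multiplication by $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$
descends to an automorphism $\rho$ of $SL_2/T$. Since conjugation by $w$ inverts
$T$, the map $\rho$ pulls this torsor back to its inverse. Since $w$ is a product of
elementary matrices, right multiplication by $w$ on $SL_2$ is $\Ao$-homotopic to the
identity.
\end{proof}

For a line bundle $M$ on $B$, the bundle of lines $\pi:\PP(\OO^r\oplus M)\to B$ is
associated with a $\Gm$-action on $\PP^r$. It is toric if $B$ is. By
Lemmas~\ref{lem:bundles}(i) and~\ref{lem:conjugation}, the two varieties
\begin{equation}
\label{eq:pair}
X^{\pm}_{r,m}=\PP\bigl(\OO^r\oplus\OO(\pm1,1)\bigr)\longrightarrow\PP^1\times\PP^m
\end{equation}
are $\Ao$-weakly equivalent. We write $s_n$ for the Chern number given by the sum of
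the $n$th powers of the Chern roots.

\begin{lemma}
\label{lem:generators}
For every $n\geq 3$, there is a pair \eqref{eq:pair} of dimension $n$ with
$s_n(X^+_{r,m})\neq s_n(X^-_{r,m})$.
\end{lemma}

\begin{proof}
Let $\xi=c_1(\OO(1))$, and write $M$ also for $c_1(M)$. Then $\xi^r(\xi+M)=0$. The
base has dimension less than $n$, so it does not contribute, and $s_n$ is the degree
of $r\xi^n+(\xi+M)^n$.

For $n=3$, take $r=m=1$. Then $\xi^3=\xi M^2$ and $(\xi+M)^3=(\xi+M)M^2$, so
$s_3=2M^2=\pm4$.

For $n\geq 4$, take $r=2$ and $m=n-3$. Then $\xi^n=(-M)^{n-2}\xi^2$ and
\[
(\xi+M)^n=(\xi+M)\bigl(M^{n-1}+(n-1)M^{n-2}\xi\bigr).
\]
Hence $s_n=\bigl(n-1+2(-1)^n\bigr)M^{n-2}=\pm\bigl(n-1+2(-1)^n\bigr)(n-2)$, which is
nonzero.
\end{proof}

\begin{theorem}
\label{thm:chern}
Let $c$ be a rational linear combination of Chern numbers in dimension $n$. Consider
the following statements:
\begin{enumerate}[(i)]
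\item $c$ agrees on any two $\Ao$-weakly equivalent smooth projective varieties of
dimension $n$.
\item $c$ agrees on any two such varieties which are toric.
\item $c$ is a linear combination of $\chi_0,\dots,\chi_n$.
\end{enumerate}
Then \textup{(i)} implies \textup{(ii)}, and \textup{(ii)} implies \textup{(iii)}.
If $k$ has characteristic zero, all three are equivalent.
\end{theorem}

\begin{proof}
The first implication is trivial. The implication from (iii) to (i) is well known in
characteristic zero. An $\Ao$-weak equivalence induces an isomorphism of Voevodsky
motives, hence of Chow motives \cite{Voevodsky}, and these determine the Hodge
numbers.

Assume (ii). Chern numbers assign to a smooth projective variety a class in the
rational complex cobordism ring $\Omega_*$, and $c$ is a linear form on $\Omega_n$.
Any sequence of classes $y_j\in\Omega_j$ with $s_j(y_j)\neq 0$ is a system of
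polynomial generators of $\Omega_*$, cf.\ \cite{Stong}.

Let $I_*\subset\Omega_*$ be the span of the differences of $\Ao$-weakly equivalent
smooth projective toric varieties. It is an ideal, because products of projective
spaces span $\Omega_*$. By Lemma~\ref{lem:generators}, it contains a polynomial
generator in every degree $j\geq 3$. So $\Omega_n=I_n+W$, where $W$ is spanned by the
classes of $(\PP^1)^{n-2j}\times(\PP^2)^j$.

The genus $\sum_p\chi_p\,y^p$ takes these classes to the polynomials
\[
(1-y)^{n-2j}(1-y+y^2)^j .
\]
They vanish to different orders at $y=1$, so they are linearly independent. Hence the
restrictions of the $\chi_p$ span the dual of $W$. Both $c$ and the $\chi_p$ vanish on
$I_n$. For the $\chi_p$, this holds over any field, because for a toric variety
$(-1)^p\chi_p$ is the rank of the homotopy invariant $CH^p$. This proves (iii).
\end{proof}

\begin{remark}
Further pairs can be extracted from the literature. For a vector bundle $E$, the
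varieties $\PP(E)$ and $\PP(E^\vee)$ are $\Ao$-weakly equivalent. Indeed, the variety
of decompositions of the fibres of $E$ into a line and a hyperplane is an affine
bundle over both. For the tangent bundle of projective space, Kotschick and Terzi\'c
\cite{KT} found that the Chern numbers of the two can differ.
\end{remark}

\section{Application: $\Ao$-$h$-cobordism classes}
\label{sec:appl}

To obtain infinitely many varieties, we need self-equivalences that act with infinite
order on the Picard group. The following is an $\Ao$-homotopy version of the
reflections of four-manifolds used by Wall \cite{Wall}.

\begin{lemma}
\label{lem:reflection}
Let $S$ be a smooth projective toric surface, and let $E\subset S$ be a
torus-invariant $(-1)$-curve. There is an automorphism $r_E$ of $S$ in the
$\Ao$-homotopy category with $r_E^*D=D+2(D\cdot E)E$ for all $D\in\Pic(S)$.
\end{lemma}

\begin{proof}
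The union of the two toric charts meeting $E$ is the blow-up of $\A^2$ at the origin,
which is a line bundle over $E\cong\PP^1$. So $S$ is $\Ao$-weakly equivalent to the
pushout of
\[
S\setminus E\longleftarrow\A^2\setminus 0\stackrel{\eta}{\longrightarrow}\PP^1 .
\]
By Lemma~\ref{lem:conjugation}, the identity of $S\setminus E$ and $\rho$ glue to a
self-equivalence $r_E$. The classes $r_E^*D$ and $D$ agree on $S\setminus E$, so they
differ by a multiple of $E$. This multiple is determined by
$(r_E^*D)\cdot E=-D\cdot E$.
\end{proof}

\begin{theorem}
\label{thm:infinite}
\begin{enumerate}[(i)]
\item The toric threefolds $X^+_{1,1}$ and $X^-_{1,1}$ are $\Ao$-weakly equivalent,
with $c_1^3=52$ and $c_1^3=44$, respectively.
\item For every $n\geq 4$, there are $\Ao$-weakly equivalent smooth projective toric
varieties $X_j$, $j\in\Z$, of dimension $n$, such that $c_1^n(X_j)$ is a nonconstant
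affine function of $j$.
\end{enumerate}
No two of the varieties in \textup{(i)}, or in \textup{(ii)}, are
$\Ao$-$h$-cobordant.
\end{theorem}

\begin{proof}
Consider $\pi:\PP(\OO\oplus M)\to B$, and put $\kappa=c_1(B)$. The first Chern class
of the total space is $v+\kappa$, where $v=2\xi+M$ satisfies $v^2=M^2$ and
$\pi_*v=2$. Hence
\[
c_1^3=2M^2+6\kappa^2\quad\text{if }\dim B=2,\qquad
c_1^4=8\kappa M^2+8\kappa^3\quad\text{if }\dim B=3 .
\]
The first formula gives $c_1^3(X^\pm_{1,1})=48\pm4$, which proves (i).

For (ii), let $S$ be the blow-up of $\PP^2$ at two torus-fixed points. Let $E$ be one
of the exceptional curves, and let $C$ be the strict transform of the line through
the two points. Both are $(-1)$-curves, and $C\cdot E=1$. The class $f=E+C$ is fixed by
$r_E^*$ and by $r_C^*$, and $r_C^*r_E^*E=E-2f$. So every class $D_j=E-2jf$ is the
pullback of $E$ under a self-equivalence of $S$. We have $D_j^2=-1$ and
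$c_1(S)\cdot D_j=1-4j$.

On $B=S\times\PP^1$, put $M_j=D_j+h$ and $Y_j=\PP(\OO\oplus M_j)$. By
Lemma~\ref{lem:bundles}(i), all the $Y_j$ are $\Ao$-weakly equivalent. From
$\kappa=c_1(S)+2h$ and $c_1(S)^2=7$, we get $\kappa^3=42$ and $\kappa M_j^2=-8j$.
Therefore $c_1^4(Y_j)=336-64j$. The varieties $X_j=Y_j\times\PP^{n-4}$ satisfy
\[
c_1^n(X_j)=\tbinom{n}{4}(n-3)^{n-4}(336-64j).
\]
The last assertion holds because Chern numbers are constant in smooth proper
families.
\end{proof}

\begin{remark}
The results leave several questions open.
\begin{enumerate}[(i)]
\item The varieties of Theorem~\ref{thm:exotic} are distinguished by a torsion class.
We do not know whether an $\Ao$-weak equivalence of smooth projective complex
varieties must preserve the rational Pontryagin classes.
\item These varieties are not $\Ao$-connected. It would be interesting to have
rational varieties which are $\Ao$-weakly equivalent but not homeomorphic.
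\item The equivalences between the pairs \eqref{eq:pair} reverse the orientation on
complex points. Theorem~\ref{thm:chern} therefore does not say which Chern numbers
are invariant under equivalences of degree $+1$. For Pontryagin numbers, this is
closely tied to the first question.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Whitehead}
A.~Asok, T.~Bachmann and M.~J.~Hopkins.
On the Whitehead theorem for nilpotent motivic spaces. arXiv:2210.05933.

\bibitem{ABH}
A.~Asok, T.~Bachmann and M.~J.~Hopkins.
On $\PP^1$-stabilization in unstable motivic homotopy theory. arXiv:2306.04631.

\bibitem{AF}
A.~Asok and J.~Fasel.
A cohomological classification of vector bundles on smooth affine threefolds.
Duke Math. J. 163 (2014).

\bibitem{AKW}
A.~Asok, S.~Kebekus and M.~Wendt.
Comparing $\Ao$-$h$-cobordism and $\Ao$-weak equivalence.
Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

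\bibitem{AM}
A.~Asok and F.~Morel.
Smooth varieties up to $\Ao$-homotopy and algebraic $h$-cobordisms.
Adv. Math. 227 (2011).

\bibitem{Bachmann}
T.~Bachmann.
Strongly $\Ao$-invariant sheaves (after F.~Morel). arXiv:2406.11526.

\bibitem{KS}
R.~C.~Kirby and L.~C.~Siebenmann.
Foundational essays on topological manifolds, smoothings, and triangulations.
Ann. of Math. Studies 88, 1977.

\bibitem{Kotschick}
D.~Kotschick.
Topologically invariant Chern numbers of projective varieties.
Adv. Math. 229 (2012).

\bibitem{KT}
D.~Kotschick and S.~Terzi\'c.
Chern numbers and the geometry of partial flag manifolds.
Comment. Math. Helv. 84 (2009).

\bibitem{McDuff}
D.~McDuff.
Some $6$-dimensional Hamiltonian $S^1$-manifolds. J. Topol. 2 (2009).

\bibitem{MorelStable}
F.~Morel.
The stable $\Ao$-connectivity theorems. $K$-Theory 35 (2005).

\bibitem{Morel}
F.~Morel.
$\Ao$-algebraic topology over a field. Lecture Notes in Math. 2052, 2012.

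\bibitem{MV}
F.~Morel and V.~Voevodsky.
$\Ao$-homotopy theory of schemes. Publ. Math. IH\'ES 90 (1999).

\bibitem{MU}
S.~Mukai and H.~Umemura.
Minimal rational threefolds. In: Algebraic geometry (Tokyo/Kyoto, 1982),
Lecture Notes in Math. 1016, 1983.

\bibitem{Petrie}
T.~Petrie.
Exotic $S^1$ actions on $\C P^3$ and related topics. Invent. Math. 17 (1972).

\bibitem{Rojtman}
A.~A.~Rojtman.
The torsion of the group of $0$-cycles modulo rational equivalence.
Ann. of Math. 111 (1980).

\bibitem{ST}
S.~Schreieder and L.~Tasin.
Algebraic structures with unbounded Chern numbers. J. Topol. 9 (2016).

\bibitem{Stong}
R.~E.~Stong.
Notes on cobordism theory. Princeton University Press, 1968.

\bibitem{Tolman}
S.~Tolman.
On a symplectic generalization of Petrie's conjecture.
Trans. Amer. Math. Soc. 362 (2010).

\bibitem{Voevodsky}
V.~Voevodsky.
Triangulated categories of motives over a field. In: Cycles, transfers, and motivic
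homology theories, Ann. of Math. Studies 143, 2000.

\bibitem{Wall}
C.~T.~C.~Wall.
Diffeomorphisms of $4$-manifolds. J. London Math. Soc. 39 (1964).

\bibitem{classify}
M.~Wendt.
Classifying spaces and fibrations of simplicial sheaves.
J. Homotopy Relat. Struct. 6 (2011).

\bibitem{Wendt}
M.~Wendt.
Fibre sequences and localization of simplicial sheaves.
arXiv preprint, 2010; revised version, April 2012.

\end{thebibliography}

\end{document}
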